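# The CFKRS formula for moments of arbitrarily high order

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge2$ we evaluate the $(2n+2)$-th moment of standard $L$-functions in a family of cusp forms of large level on $\mathrm{GL}(n)$ over $\mathbb Q$. We obtain all $\binom{2n+2}{n+1}$ main terms predicted by Conrey, Farmer, Keating, Rubinstein and Snaith, with a power saving. We deduce the Keating–Snaith asymptotic for the $2r$-th moment of this family for every $r\le n+1$. The results are unconditional.

## 1. Introduction

### 1.1. Previous results

The Keating–Snaith conjecture [KS] predicts that in a unitary family of conductor $q$ the mean of $|L(\frac12)|^{2r}$ is asymptotic to $a_rg_r(\log q)^{r^2}$. Here $a_r$ is an Euler product and
$$g_r=\prod_{j=0}^{r-1}\frac{j!}{(r+j)!},\qquad (r^2)!\,g_r=1,\ 2,\ 42,\ 24024,\ 701149020,\dots$$
The recipe of [CFKRS] refines this to a sum of $\binom{2r}r$ terms, obtained from a diagonal term by swapping shifts.

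Blomer and Harcos [BH] evaluated a fourth moment on $\mathrm{GL}(2)$ with an average over $t$. They asked for a conceptual explanation of the off-diagonal main terms in such problems. They also noted that the $L^2$-method of Sarnak and Duke, in its basic form, gives only upper bounds. Beyond the fourth moment the following is known.

* The sixth moment was evaluated with a power saving for Dirichlet $L$-functions averaged over the modulus [CIS], and for holomorphic forms on $\Gamma_1(q)$ [CL]. Both results include a short $t$-average, removed in the first case in [CLMR1].
* The leading term of the eighth moment of the Dirichlet family was obtained in [CLMR2]. Chandee, Dunn, Li and Stucky announced work on the eighth moment for $\Gamma_1(q)$ in 2024.
* On $\mathrm{GL}(3)$ there is an upper bound for a sixth moment [BBM].
* On $\mathrm{GL}(n)$, the second moment of $L(\frac12,\pi\times\pi_0)$ with $\pi_0$ *cuspidal* was bounded in [Bl] and evaluated in [J] and [DJN].

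Jana [J, §1] proposed the $2n$-th moment on $\mathrm{PGL}(n)$ and the $(2n+2)$-th moment on $\mathrm{GL}(n)$ as targets in the conductor aspect, and asked whether the random matrix constants appear. The obstacle he identified is the growth of the minimal parabolic Eisenstein series.

To our knowledge, no family over a number field has had its $2r$-th moment evaluated for any $r\ge5$, or with a power saving for $r=4$. Existing methods detect only the terms with at most one swap and their mirror images; see the discussion in [Č].

### 1.2. New results

Fix $n\ge2$ and put $k=n+1$. Fix a prime $p$ and a unitary supercuspidal representation $\sigma$ of $\mathrm{GL}_n(\mathbb Q_p)$, of conductor $\mathcal N_\sigma$. For a prime $q\ne p$, let $\mathcal F(q)$ be the set of unitary cuspidal automorphic representations $\pi$ of $\mathrm{GL}_n(\mathbb A_{\mathbb Q})$ such that

* $\pi_q$ has conductor $q$;
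* $\pi_p$ is an unramified twist of $\sigma$;
* $\pi$ is unramified at all other places, including $\infty$.

The central character is not fixed. The conductor of $\pi$ is $\mathcal N=q\mathcal N_\sigma$. With $\Gamma_{\mathbb R}(s)=\pi^{-s/2}\Gamma(s/2)$, write
$$L(s,\pi)=\prod_\ell\prod_{j=1}^n(1-a_{j,\ell}\ell^{-s})^{-1},\qquad \Lambda(s,\pi)=L(s,\pi)\prod_{j=1}^n\Gamma_{\mathbb R}(s+\mu_j),\qquad \mu_\pi=(\mu_j).$$
We use the harmonic weight $1/\mathcal L(\pi)$, where
$$\mathcal L(\pi)=\operatorname*{Res}_{s=1}\ \prod_{i,j}\Big(\Gamma_{\mathbb R}(s+\mu_i+\bar\mu_j)\prod_\ell(1-a_{i,\ell}\bar a_{j,\ell}\ell^{-s})^{-1}\Big).$$
This is $\Lambda(1,\pi,\mathrm{Ad})$ up to the factors at $p$ and $q$. Put
$$\int_{\mathcal F(q)}A(\pi)\,d\pi=\sum_{\pi_0}\frac1{\mathcal L(\pi_0)}\int_{\mathbb R}A(\pi_0\otimes|\det|^{it})\,dt,$$
where $\pi_0$ runs over the members of $\mathcal F(q)$ with central character trivial on $\mathbb R_{>0}$.

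Let $V$ be a constant plus the Fourier–Laplace transform of a symmetric function in $C_c^\infty(\mathbb R^n)$; for example, $V=1$. For $\alpha,\beta\in\mathbb C^k$ define
$$\mathcal M(q;\alpha,\beta)=\int_{\mathcal F(q)}V(\mu_\pi)\prod_{i=1}^k\Lambda(\tfrac12+\alpha_i,\pi)\Lambda(\tfrac12+\beta_i,\tilde\pi)\,d\pi .$$
Put $\omega=\sum_i(\alpha_i+\beta_i)$ and $\zeta^{(p)}(s)=(1-p^{-s})\zeta(s)$. On $(i\mathbb R)^n$ let $d_{\rm pl}\mu=|d\mu|/\prod_{i\ne j}\Gamma_{\mathbb R}(\mu_i-\mu_j)$. The diagonal term is
$$D(\alpha,\beta)=\frac{\prod_{i,j\le k}\zeta^{(p)}(1+\alpha_i+\beta_j)}{\zeta^{(p)}(k+\omega)}\int V(\mu)\prod_{i\le k,\,j\le n}\Gamma_{\mathbb R}(\tfrac12+\alpha_i+\mu_j)\Gamma_{\mathbb R}(\tfrac12+\beta_i-\mu_j)\,d_{\rm pl}\mu .$$

Throughout, $S,T$ denote subsets of $[k]=\{1,\dots,k\}$ **of equal size**. Put $\omega_{S,T}=\sum_{i\in S}\alpha_i+\sum_{j\in T}\beta_j$. The pair $(\alpha,\beta)^{S,T}$ is obtained by replacing $(\alpha_i)_{i\in S}$ by $(-\beta_j)_{j\in T}$, and $(\beta_j)_{j\in T}$ by $(-\alpha_i)_{i\in S}$.

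**Theorem 1.** *There is a constant $C=C(n,\sigma)>0$ such that, uniformly for $(\alpha,\beta)$ in a fixed neighbourhood of $0$,*
$$\mathcal M(q;\alpha,\beta)=Cq^n\Big(\sum_{S,T}\mathcal N^{-\omega_{S,T}}D\big((\alpha,\beta)^{S,T}\big)+O_{n,\sigma,V}\big(q^{-(n-1+\Re\omega)/2}\big)\Big).$$
*In particular, there is a polynomial $\mathcal P$ of degree $(n+1)^2$ such that*
$$\int_{\mathcal F(q)}|\Lambda(\tfrac12,\pi)|^{2n+2}\,d\pi=q^n\,\mathcal P(\log q)+O\big(q^{(n+1)/2}\big).$$

**Theorem 2.** *Let $\Omega\subset\mathbb R^n$ be bounded, permutation invariant and Jordan measurable, with positive volume. Let $\mathcal F(q,\Omega)=\{\pi\in\mathcal F(q):\Im\mu_\pi\in\Omega\}$. As $q\to\infty$ we have $\int_{\mathcal F(q,\Omega)}d\pi\sim Cq^n\int_{i\Omega}d_{\rm pl}\mu$, with the same $C$. For every integer $1\le r\le n+1$,*
$$\frac{\int_{\mathcal F(q,\Omega)}|L(\frac12,\pi)|^{2r}\,d\pi}{\int_{\mathcal F(q,\Omega)}d\pi}\sim a_r\,g_r\,(\log q)^{r^2}.$$
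*Here $a_r=(1-1/p)^{r^2}$ for $r\le n$, and $a_k=(1-1/p)^{k^2}/\zeta^{(p)}(k)$.*

Theorem 1 is the prediction of the recipe. By Schur orthogonality and (3) below, the Euler factor of $D$ at $\ell$ is the mean of the local $L$-factors over Satake parameters in $U(n)$. At $q$ the recipe uses $U(n-1)$, a change smaller than our error term.

The degree grows with the order of the moment, so nothing follows for $\zeta(s)$, and we obtain no subconvexity. The average over $t$ and the condition at $p$ are both used in the proof.

### 1.3. Method

The moment is the squared $L^2$-norm of an Eisenstein series on $\mathrm{GL}(n+1)$ restricted to translates of $\mathrm{GL}(n)$. We rewrite it as the integral of a product of two Eisenstein series against a function counting lattice points on a quadric. For cusp forms, identities of this kind are used in [DGG].

We then decompose the space of lattices by the Harder–Narasimhan filtration, adapting the truncations of Arthur [A] and Ichino–Yamana [IY]. This explains the off-diagonal main terms: for $0<j<k$, **the terms with $j$ swaps come from the cusp of $\mathrm{GL}(k)$ of type $(k-j,j)$**. The geometry is needed only for the shape of the expansion. The coefficients are then forced by the diagonal and the functional equation.

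## 2. Notation and standard facts

Let $G=\mathrm{GL}_k$, and embed $H=\mathrm{GL}_n$ by $h\mapsto\mathrm{diag}(h,1)$. Write $[G]=G(\mathbb Q)\backslash G(\mathbb A)$, and similarly for other groups. Groups and measures act on functions by right translation. Let $K=\prod K_\ell$ be the standard maximal compact subgroup. At finite places, the groups of integral points have volume $1$. Let $N\subset G$ and $N_H\subset H$ be the upper unipotent groups, and $\psi$ the standard character. Put
$$u(x)=\begin{pmatrix}1_n&x\\0&1\end{pmatrix},\qquad \mathrm{Mir}=\{u(x)h\}.$$

For a standard parabolic $P=MU$, let $b(P)$ be its number of blocks, $\delta_P$ its modulus character, and $A_P$ the group of positive real block scalars. The constant term of $\Phi$ is $\Phi_P$. The parabolic of type $(j,k-j)$ is $P_j=M_jU_j$. We write $\|g\|$ for the height of $g$, or on an automorphic quotient for the least height of a representative. The letter $B$ denotes a constant that may change from line to line.

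Put $\eta=1/(16k^3)$. For $0\le r\le k$ let
$$\mathcal D_r=\{(\alpha,\beta):\ |\alpha_i|,|\beta_i|<\eta\ \ (i\le r),\quad \Re\alpha_i,\Re\beta_i>-\eta\ \ (i>r)\}.$$
Let $\mathcal D_r^+$ be the subset where $\Re\alpha_i,\Re\beta_i>k$ for $i>r$. Thus $\mathcal D_k^+=\mathcal D_k\subset\dots\subset\mathcal D_0$.

**Eisenstein series** [MW, II.1.7 and IV.1]. Let $E_\alpha$ be the spherical Eisenstein series on $G$ induced from $|\cdot|^{\alpha_1},\dots,|\cdot|^{\alpha_k}$, multiplied by $\prod_{i<j}(\Gamma_{\mathbb R}\zeta)(1+\alpha_i-\alpha_j)$. If $P$ has type $(k_1,\dots,k_b)$, its constant term is a sum over the ordered partitions $\mathbf S=(S_1,\dots,S_b)$ of $[k]$ with $|S_j|=k_j$. The term indexed by $\mathbf S$ transforms on the left under the centre of $M(\mathbb A)$ by
$$\delta_P(z)^{1/2}\prod_j|z_j|^{\sum_{i\in S_j}\alpha_i}.\tag{1}$$
Off a locally finite union of hyperplanes, $E_\alpha$ and these terms are holomorphic in $\alpha$ and of uniform moderate growth, locally uniformly in $\alpha$.

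Call $(\alpha,\beta)$ *generic* if $\alpha$ and $\bar\beta$ avoid these hyperplanes, the two corresponding principal series of $G(\mathbb Q_p)$ are irreducible, and the $\omega_{S,T}$ are distinct. This excludes a locally finite union of hyperplanes. **In §§3–5, $(\alpha,\beta)\in\mathcal D_0$ is generic, and estimates are uniform on compact sets of such points.**

Suppose $\Phi$ is smooth on $[G]$ and of uniform moderate growth. For $u\in N(\mathbb A)$, a positive real diagonal matrix $y$, and $g$ in a compact set, we have for every $A>0$
$$(\Phi-\Phi_{P_j})(uyg)\ll_A\Big(\max_{i\le j<i'}y_{i'}/y_i\Big)^A\|y\|^B.\tag{2}$$
Here $B$ depends only on the growth exponent of $\Phi$. This follows by integrating by parts in the Fourier expansion along the abelian group $U_j$; compare [MW, I.2.10]. The same holds on Levi subgroups.

**Whittaker functions** (see [Co] for the general theory). The Whittaker function of $E_\alpha$ is $\prod_{\ell\le\infty}W^\circ_{\alpha,\ell}$. For $\ell<\infty$, Shintani's formula gives $W^\circ_{\alpha,\ell}(\ell^\lambda)=\delta^{1/2}(\ell^\lambda)s_\lambda(\ell^{-\alpha})$ for dominant $\lambda$, and $0$ otherwise. Here $s_\lambda$ is the Schur function and $\delta$ is the modulus character of the Borel subgroup. Cauchy's identity gives
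$$\sum_{\lambda_1\ge\dots\ge\lambda_n\ge0}\frac{s_\lambda(\ell^{-\alpha})s_\lambda(\ell^{-\beta})}{\ell^{|\lambda|}}=(1-\ell^{-k-\omega})\prod_{i,j}(1-\ell^{-1-\alpha_i-\beta_j})^{-1}.\tag{3}$$

Let $\pi$ be unitary cuspidal on $H$. For $w$ in the $\psi^{-1}$-Whittaker model of $\pi_\ell$, put
$$Z(W,w)=\int_{N_H\backslash H}W(h)w(h)\,dh,\qquad\|w\|^2=\zeta_\ell(n)\int_{N_{n-1}\backslash\mathrm{GL}_{n-1}}|w|^2 .$$
We use the following results. Unspecified constants in them depend only on $n$ and the Haar measures.

**(W1)** If $w$ is the normalized spherical vector, then $Z(W^\circ_{\alpha,\ell},w)=\prod_iL(\frac12+\alpha_i,\pi_\ell)$ and $\|w\|^2=L(1,\pi_\ell\times\tilde\pi_\ell)$. At $\infty$ these hold up to constants [St].

**(W2)** A factorizable $\varphi\in\pi$, normalized spherical outside a finite set $\Sigma\ni\infty$, has $\|\varphi\|^2=\mathrm{const}\cdot\operatorname{Res}_{s=1}L^\Sigma(s,\pi\times\tilde\pi)\prod_{\ell\in\Sigma}\|w_\ell\|^2$ [JS1].

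**(W3)** The transform $W\mapsto Z(W,w_\mu)$, with $w_\mu$ the normalized spherical vector of parameter $\mu$, is a constant times an isometry from $L^2(N_H(\mathbb R)\backslash H(\mathbb R)/O(n),\psi)$ into $L^2(d_{\rm pl}\mu)$ [Wa, Ch. 15], [GK].

**(W4)** Let $K_1(q)\subset H(\mathbb Z_q)$ consist of the matrices with last row $\equiv e_n\bmod q$. Then $\pi_q$ has a nonzero $K_1(q)$-fixed vector exactly when its conductor divides $q$. If the conductor is $q$, this vector is unique up to scalars. Its values at $\mathrm{diag}(q^\lambda,1)$ are given by Shintani's formula with the parameters $a_{j,q}$, at most $n-1$ of which are nonzero [JPSS], [Ma].

**(W5)** At unramified places, $|a_{j,\ell}|\le\ell^\vartheta$ and $|\Re\mu_j|\le\vartheta$, where $\vartheta=\frac12-\frac1{n^2+1}$ [LRS]. Note that $2\eta<\frac12-\vartheta$.

**(W6)** Over $\mathbb Q_p$, the $\mathrm{Mir}$-module $C_c^\infty(N\backslash\mathrm{Mir},\psi)$ is irreducible [BZ]. Restriction to $H$ is injective on the Whittaker model of an irreducible generic representation of $G$ [JS2].

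## 3. The test vector

Fix $W_\sigma\ne0$ in the $\psi^{-1}$-Whittaker model of $\sigma$.

**Lemma 3.** *There is a finite linear combination $\mathfrak t$ of elements of $G(\mathbb Q_p)$, independent of $\alpha$, such that $W_p=\mathfrak tW^\circ_{\alpha,p}$ satisfies $W_p(h)=\overline{W_\sigma(h)}\,\mathbf 1_{|\det h|=1}$ on $H(\mathbb Q_p)$.*

*Proof.* We use Howe's vectors. The group $J_0=\{g:(g-1)_{ij}\in p^{1+2(i-j)}\mathbb Z_p\}$ is conjugate to the principal congruence subgroup of level $p$, and $\psi_0(g)=\psi(\sum g_{i,i+1})$ is a character of it. Let $W_1$ be the average of $W^\circ_{\alpha,p}$ over $J_0$ against $\psi_0^{-1}$. The lower triangular part of $J_0$ lies in $K_p$, so $W_1(1)=1$ by the Iwahori factorization.

Suppose $W_1(g)\neq0$ with $g\in\mathrm{GL}_j$ and $j\le n$. Equivariance under the part of $J_0\cap N$ in column $j+1$ forces $(g-1)_{ji}\in p^{1+2(j-i)}\mathbb Z_p$ for $i\le j$. Hence $g\in N_H\,\mathrm{GL}_{j-1}\,(J_0\cap H)$. By descending induction, $W_1|_H$ is supported on $N_H(J_0\cap H)$, where equivariance determines it. So $W_1|_{\rm Mir}$ is a nonzero element of $C_c^\infty(N\backslash\mathrm{Mir},\psi)$ independent of $\alpha$.

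The required function also defines an element of this space, because $\sigma$ is supercuspidal. Apply (W6). ∎

By the spherical Paley–Wiener theorem there is a compactly supported bi-$O(n)$-invariant measure $\phi_V$ on $H(\mathbb R)$ with $Z(\phi_VW,w_\mu)=V(\mu)Z(W,w_\mu)$. Put
$$\Phi=\phi_V\mathfrak tE_\alpha,\qquad\Phi'=\overline{\mathfrak tE_{\bar\beta}},\qquad F=\Phi\Phi'.$$
Fix an open subgroup $J\subset K_p$ that contains the scalars $\mathbb Z_p^\times$ and fixes $\Phi,\Phi'$ for all $\alpha,\beta$.

Let $X$ be the variety of pairs $(v,\xi)$, where $v$ is a row and $\xi$ a column of length $k$, with $v\xi=1$. The group $G$ acts transitively by $(v,\xi)g=(vg,g^{-1}\xi)$. The stabilizer of $o=(e_k,e_k^t)$ is $H$.

**Lemma 4.** *Let $g\in G(\mathbb A)$ and $1\le j\le n$. Suppose that $(v,\xi)g_p\in oJ$ for some $(v,\xi)\in X(\mathbb Q_p)$ such that the first $j$ coordinates of $v$ vanish or the last $k-j$ coordinates of $\xi$ vanish. Then $\Phi_Q(g)=0$ for every standard $Q\subset P_j$. The same holds for $\Phi'$, and for archimedean derivatives of either function.*

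*Proof.* The hypothesis is invariant under left multiplication of $g$ by $P_j(\mathbb A)$, so it suffices to treat $Q=P_j$. We may assume $(v,\xi)g_p=o$.

Let $\Pi_p$ be the principal series containing $W_p$. By Lemma 3 and (W6), all proper Jacquet modules of the $H(\mathbb Q_p)$-module generated by $W_p$ vanish. The number $\Phi_{P_j}(g)$ is the value at $W_p$ of a linear form on $\Pi_p$ invariant under $U'=g_p^{-1}U_jg_p$. The group $U'$ is the unipotent radical of the stabilizer of a proper nonzero space $Y$ of rows. By hypothesis, $e_k\in Y$ or $Y\subset Y_H:=\mathbb Q_p^n\times\{0\}$.

If $Y\cap Y_H$ is neither $0$ nor $Y_H$, then $U'$ contains the unipotent radical of a proper parabolic of $H$. So the form vanishes at $W_p$.

Otherwise $Y=\mathbb Q_pe_k$ or $Y=Y_H$, and $H\times\mathrm{GL}_1$ is a Levi factor of the stabilizer. The Jacquet module $(\Pi_p)_{U'}$ then has a finite filtration by principal series of $H$, so it has no supercuspidal subquotient [BZ]. Hence the image of $W_p$ in it is zero. ∎

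**Lemma 5.** *The following hold for $\Phi$, $\Phi'$ and their archimedean derivatives.*

(a) *For $g$ in a compact set with $g_p\in J$, the function $h\mapsto\Phi(hg)$ on $[H]$ is cuspidal and is $O_A(\|h\|^{-A})$ for all $A$.*

(b) *On $\mathrm{Mir}(\mathbb A)$ we have $\Phi(g)=\sum_{\gamma\in N_H(\mathbb Q)\backslash H(\mathbb Q)}W(\gamma g)$, where $W$ is the Whittaker function of $\Phi$.*

(c) *On $\mathrm{Mir}(\mathbb A)$ we have $\Phi(g)\ll_A(1+|\det g|)^{-A}|\det g|^{-B}$, where $B$ depends only on the growth exponent of $\Phi$.*

*Proof.* (a) Cuspidality follows from the vanishing of the Jacquet modules just noted. Let $h$ lie in a Siegel set, with diagonal part $y_1\gg\dots\gg y_n$. Choose a permutation matrix $\gamma$ that moves the last entry of $(y_1,\dots,y_n,1)$ to a position $i$ respecting this ordering. Two consecutive entries, in positions $j$ and $j+1$ say, then have ratio $\gg\|y\|^{1/k}$. Lemma 4 with $(v,\xi)=(e_i,e_i^t)$ gives $\Phi_{P_j}(\gamma hg)=0$. Now apply (2).

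(b) By Lemma 4, every $\Phi_{P_j}$ vanishes on $\mathrm{Mir}(\mathbb A)$. So (b) is the Fourier expansion of a cuspidal function on the mirabolic group [Co].

(c) Take $g=u(x)h$ with $h$ as in (a). If $y_1>1$, some $j\le n$ has $y_j/\max(y_{j+1},\dots,y_n,1)\gg y_1^{1/n}$. Thus (2) gives $\Phi(g)\ll(1+y_1)^{-A}\|y\|^B$, which is also true for $y_1\le1$. Finally, use $|\det h|\ll y_1^n$ and $y_n^{-1}\ll y_1^{n-1}/|\det h|$. ∎

The rest of the paper evaluates
$$I(q)=\sum_{x\in(q^{-1}\mathbb Z_q/\mathbb Z_q)^n}\int_{[H]}F(hu(x))\,dh,$$
where $u(x)$ is placed at $q$.

## 4. The spectral side

**Proposition 6.** *We have $I(q)=C_1\mathcal M(q;\alpha,\beta)+O(q^{1/4})$, where $C_1=C_1(n,\sigma)>0$. For fixed $q$, the integral of the absolute value of the integrand of $\mathcal M$ is locally bounded in generic $(\alpha,\beta)$.*

*Proof.* By Lemma 5(a) we may apply Parseval's identity in the cuspidal spectrum of $[H]$. Cauchy–Schwarz and Bessel's inequality give the assertion about absolute convergence.

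For a cusp form $\varphi$, the integral $\int\Phi(hu(x))\varphi(h)|\det h|^sdh$ is entire. For large $\Re s$ it unfolds by Lemma 5(b) into a product of local integrals. Let $W_\ell$ and $W_\ell^*$ be the local Whittaker functions of $\Phi$ and $\overline{\Phi'}$, and put
$$\mathcal B(W,W^*)=\sum_wZ(W,w)\overline{Z(W^*,w)},$$
summed over an orthonormal basis of $\pi_\ell$. Only $\pi$ unramified outside $p,q$ contribute. By (W1) and (W2), it remains to compute the factors at $p$ and $q$.

*The place $p$.* The integral $Z(W_p,w)$ is a value of a pairing of $\bar\sigma$ with $\pi_p$ that is invariant under $\{|\det h|=1\}$. So it vanishes unless $\pi_p$ is an unramified twist of $\sigma$. In that case $\mathcal B(W_p,W_p^*)$ is positive and, by Lemma 3, independent of the twist and of $\alpha,\beta$.

*The place $q$.* We have $W_q(hu(x))=\psi(e_nhx)W_q(h)$, and the row $e_nh$ is integral on the support. For $\varrho\in\mathbb F_q^n$ put $W_\varrho(h)=W_q(h)\mathbf 1_{e_nh\equiv\varrho}$. The functions $W_\varrho$ with $\varrho\ne0$ are $H(\mathbb Z_q)$-translates of one another. Summing over $x$, we find that the local factor is
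$$q^n\mathcal B(W_0,W_0^*)+q^n(q^n-1)\mathcal B(W_{e_n},W_{e_n}^*).\tag{4}$$
Here $W_0$ is spherical and $W_{e_n}$ is fixed by $K_1(q)$, so the conductor of $\pi_q$ divides $q$.

For $w$ fixed by $K_1(q)$ and $\lambda_1\ge\dots\ge\lambda_{n-1}\ge0$, put $w[\lambda]=\delta_{n-1}^{-1/2}(q^\lambda)\,w(\mathrm{diag}(q^\lambda,1))$, where $\delta_{n-1}$ is the Borel modulus character of $\mathrm{GL}_{n-1}$. The Iwasawa decomposition gives
$$Z(W_{e_n},w)=\frac1{q^n-1}\sum_\lambda w[\lambda]s_\lambda(q^{-\alpha}),\qquad\|w\|^2=\frac{q^n}{q^n-1}\sum_\lambda|w[\lambda]|^2.\tag{5}$$
If $\pi_q$ has conductor $q$, then $w[\lambda]=q^{-|\lambda|/2}s_\lambda((a_{j,q})_j)$ for the newvector. By Cauchy's identity, (4) equals
$$\prod_iL(\tfrac12+\alpha_i,\pi_q)L(\tfrac12+\beta_i,\tilde\pi_q)\cdot\prod_{i,j}(1-a_{i,q}\bar a_{j,q}/q).$$
These $\pi$ therefore contribute exactly $C_1\mathcal M$.

*Oldforms.* Let $\pi_q$ be unramified, with normalized spherical vector $w^\circ$. By Shintani's formula and (W5), $Z(W_0,w^\circ)\ll q^{-n/2+n\eta}$.

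The $K_1(q)$-fixed space has dimension $n$. It is spanned by the images of $w^\circ$ under the Hecke operators of $\mathrm{GL}_{n-1}$ attached to $\mathrm{diag}(q^{-1}1_j,1_{n-1-j})$, for $0\le j<n$ [Re]. Up to a constant, the $j$-th operator multiplies $\sum w[\lambda]s_\lambda(Y)$ by the elementary symmetric polynomial $\mathrm e_j(Y_1,\dots,Y_{n-1})$. So every fixed vector satisfies
$$\sum_\lambda w[\lambda]s_\lambda(Y)=\Big(\sum_{j=0}^{n-1}\gamma_j\mathrm e_j(Y)\Big)\prod_{i,j}(1-q^{-1/2}a_{i,q}Y_j)^{-1}$$
for some $\gamma_j\in\mathbb C$. The product has modulus $\asymp1$ when all $|Y_j|\le q^{2\eta}$. Schur orthogonality on the tori of radii $q^{2\eta}$ and $1$ gives
$$\sum_\lambda|w[\lambda]|^2q^{4\eta|\lambda|}\ll q^{4n\eta}\sum_j|\gamma_j|^2\ll q^{4n\eta}\|w\|^2 .$$
Cauchy–Schwarz in (5) now gives $Z(W_{e_n},w)\ll q^{-n+2n\eta}\|w\|$. Hence (4) is $O(q^{4n\eta})$.

In the spectral expansions of $\int_{[H]}|\Phi|^2$ and $\int_{[H]}|\Phi'|^2$, the factor at $q$ is $\asymp1$ by (W1) and (W5). By Cauchy–Schwarz, the oldforms therefore contribute $O(q^{4n\eta})$ in total. ∎

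## 5. The geometric side

Put $\Delta_k=q^{(n+1-\omega)/2}$, and $\Delta_r=q^{(n+1)/2}$ for $r<k$.

**Proposition 7.** *There are functions $c_{S,T}(\alpha,\beta)$, independent of $q$, such that the following holds for each $0\le r\le k$. If $S,T\subset[r]$, then $c_{S,T}$ is holomorphic on the generic part of $\mathcal D_r$. On the generic part of $\mathcal D_r^+$,*
$$I(q)=q^n\sum_{S,T\subset[r]}c_{S,T}(\alpha,\beta)\,q^{-\omega_{S,T}}+O(|\Delta_r|).$$

### 5.1. A counting function

Put $A_0=10k^2$. There are $\phi_1,\phi_2\in C_c^{A_0}(G(\mathbb R))$ and an element $\mathfrak D$ of the enveloping algebra such that $F=\phi_1\mathfrak DF+\phi_2F$ for all smooth $F$ [A, §4]. By Leibniz's rule, it suffices to prove Proposition 7 with $F$ replaced by $\phi_\infty(\Phi\Phi')$, where $\phi_\infty\in C_c^{A_0}(G(\mathbb R))$ and $\Phi,\Phi'$ are replaced by fixed derivatives. In this section $\Phi,\Phi'$ denote these derivatives, and $F=\Phi\Phi'$.

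Let $\phi=\prod_{\ell\le\infty}\phi_\ell$, where
$$\phi_p=\mathbf 1_J/\mathrm{vol}(J),\qquad\phi_q=\mathbf 1_{qK_q}+\sum_x\mathbf 1_{u(x)K_q},$$
and $\phi_\ell=\mathbf 1_{K_\ell}$ at the other primes. Define $f=\prod f_\ell$ on $X(\mathbb A)$ by $f(og)=\int_{H(\mathbb A)}\phi(hg)\,dh$. Then $f_\infty\in C_c^{A_0}(X(\mathbb R))$, the function $f_p$ is a multiple of $\mathbf 1_{oJ}$, and $f_\ell=\mathbf 1_{X(\mathbb Z_\ell)}$ for $\ell\nmid pq$. Moreover
$$f_q(v,\xi)=\mathbf 1[v\in\mathbb Z_q^k,\ q\xi\in\mathbb Z_q^k].$$
Indeed, the sum over $x$ gives the part of this set where $v$ is primitive, as one checks after moving $v$ to $e_k$ by $K_q$. The coset $qK_q$ gives the rest.

Put $\Theta(g)=\sum_{(v,\xi)\in X(\mathbb Q)}f((v,\xi)g)$. Unfolding, justified by Lemma 5(a), gives
$$\int_{[G]}F\Theta=\int_{[H]}\phi F=I(q)+q^{-\omega}\int_{[H]}\phi_\infty F.\tag{6}$$
The last term is $O(q^{1/4})$, which is admissible.

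### 5.2. Decomposition of $F$

We use the Harder–Narasimhan filtration of a Euclidean lattice [Gr] in the following form. For $g\in G(\mathbb A)$ there are a unique standard parabolic $R$, a unique $\gamma\in R(\mathbb Q)\backslash G(\mathbb Q)$ and a unique $y\in A_R$ such that
$$\gamma g=umy\kappa,\qquad u\in U_R(\mathbb A),\quad m\in M_R(\mathbb A)^1,\quad \kappa\in K,$$
where the blocks of $m$ are semistable and the block entries of $y$ decrease strictly. The semistable points form a compact subset of $[M_R]^1$, invariant under the maximal compact subgroup.

Put $F^Q=\Phi_Q\Phi'_Q$. If $P\supset R$ and $\gamma\in P(\mathbb Q)$, define
$$\Psi_P(g)=\sum_{R\subset Q\subset P}(-1)^{b(Q)-b(P)}F^Q(\gamma g).$$
Otherwise put $\Psi_P(g)=0$. The sum $\sum_{P\supset Q}(-1)^{b(Q)-b(P)}$ vanishes unless $Q=G$. Hence
$$F(g)=\sum_P\ \sum_{\gamma'\in P(\mathbb Q)\backslash G(\mathbb Q)}\Psi_P(\gamma'g).\tag{7}$$

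**Lemma 8.** *Let $P=MU$ have type $(k_1,\dots,k_b)$. For $u\in U(\mathbb A)$, $m\in[M]^1$, $y=(y_1,\dots,y_b)\in A_P$ and $\kappa\in K$,*
$$\Psi_P(umy\kappa)=\delta_P(y)\prod_{j<b}\mathbf 1[y_j/y_{j+1}>t_j(m)]\ \sum_\nu y_1^{\nu_1}\cdots y_b^{\nu_b}\,\Psi_{P,\nu}(m,\kappa).$$
*Here $1\le t_j(m)\ll\|m\|^B$ and the sum is finite. Each $\Psi_{P,\nu}$ is holomorphic in $(\alpha,\beta)$ and is $O_A(\|m\|^{-A})$ for all $A$. We have $\sum\nu_j=\omega$, and $\omega_j:=\nu_{j+1}+\dots+\nu_b$ equals some $\omega_{S,T}$ with $|S|=k_{j+1}+\dots+k_b$.*

*Proof.* Apply the filtration to each block of $m$. This gives $R\subset P$, $\gamma\in M(\mathbb Q)$ and $\gamma m=u'm'y'\kappa'$, with $m'$ semistable and $y'\in A_R$ decreasing within each block of $P$. By uniqueness, the condition in the definition of $\Psi_P(umy\kappa)$ holds exactly when the $R$-block entries of $y'y$ decrease strictly. In that case $(R,\gamma)$ is the pair attached to $umy\kappa$.

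This gives the indicator function, with $t_j(m)$ equal to the largest entry of $y'$ in block $j+1$ divided by the smallest entry in block $j$. Decompose $\Phi_P$ and $\Phi'_P$ according to (1). This gives the stated exponents, with
$$\Psi_{P,\nu}(m,\kappa)=\sum_{R\subset Q\subset P}(-1)^{b(Q)-b(P)}\big((\Phi_{P,\mathbf S})_Q\,(\Phi'_{P,\mathbf T})_Q\big)(\gamma m\kappa).$$

We may take $m'$ in a fixed compact set. If $R=P$, the decay is trivial. Otherwise let $Y$ be the largest ratio of consecutive diagonal entries of $y'$ within a block of $P$, attained at positions $i,i+1$. Then $\|m\|\ll Y^B$. Pair each $Q\not\subset P_i$ with $Q\cap P_i$. Apply (2) on $M$ to each factor and integrate over $[U_Q\cap M]$. This shows that the two paired products differ by $O_A(Y^{-A})$. They have opposite signs, so the lemma follows. ∎

By (7), $\int_{[G]}F\Theta=\sum_PI_P$, where for suitable Haar measures
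$$I_P=\int_K\int_{[M]^1}\int_{A_P}\Psi_P(my\kappa)\,\Theta_P(my\kappa)\,\delta_P(y)^{-1}\,d^\times y\,dm\,d\kappa .$$
Absolute convergence follows from the computations below, applied with $|\Psi_{P,\nu}|$, $\Re\nu$, and a smooth compactly supported majorant of $|f_\infty|$.

### 5.3. The terms with $P\ne G$

Put $d=k_1$, $e=k_b$ and $c=k-d-e\ge0$. Split $v=(v',v^\circ,v'')$ and $\xi=(\xi',\xi^\circ,\xi'')$ into pieces of lengths $d,c,e$. The group $U$ fixes $v'$ and $\xi''$.

Call $\kappa$ *good* if the support of $\kappa_pf_p$ contains no point with $v'=0$ or $\xi''=0$. If $\kappa$ is not good, Lemma 4 shows that $\Phi_Q$ vanishes on $P(\mathbb A)\kappa$ for all $Q\subset P$. Hence so does $\Psi_P$. We may therefore assume that $\kappa$ is good. Then only points with $v'\ne0$ and $\xi''\ne0$ contribute to $\Theta(umy\kappa)$.

**The constant term.** The fibre of $X$ over such a pair $(v',\xi'')$ is an affine space on which $U$ acts transitively. To see transitivity, use $v'\ne0$ to move $v$ to $(v',0,0)$. Since $\xi''\neq0$, the stabilizer of this vector can move $\xi^\circ$ to $0$ and can translate $\xi'$ by any vector annihilated by $v'$. The invariant Tamagawa measure on the fibre is the Leray measure used in the definition
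$$f^\natural(v',\xi'')=\int f(v,\xi)\,\delta(v\xi-1)\,dv^\circ\,dv''\,d\xi'\,d\xi^\circ .$$
Unipotent groups have Tamagawa number $1$. Unfolding the integral over $[U]$ and changing variables gives
$$\Theta_P(my\kappa)=y_1^dy_b^{-e}\sum_{v',\xi''\ne0}(\kappa f)^\natural(y_1v'm_1,\ y_b^{-1}m_b^{-1}\xi'').$$
By (1), $\Psi_P$ is left invariant under block scalars with entries in $\hat{\mathbb Z}^\times$. We may thus average $\Theta_P$ over these. Write the average as $y_1^dy_b^{-e}\theta(y_1,y_b^{-1})$.

**Local factors.** The map $X\to\{(v',\xi'')\}$ is a submersion everywhere. Indeed, the gradient of $v\xi$ in the other variables is $(\xi^\circ,\xi'',v',v^\circ)$, and its vanishing would force $v\xi=0$. So $(\kappa f)_\infty^\natural$ is compactly supported and of class $C^{A_0}$, and $(\kappa f)_p^\natural$ is a Schwartz–Bruhat function.

For a prime $\ell\ne p$, let $\mathbf 1_j$ be the indicator function of $\ell^j\mathbb Z_\ell^{d+e}$. Write $\delta(t)=\int\psi(xt)\,dx$ and split according to $|x|$. We find that the fibre integral of $\mathbf 1_{\mathbb Z_\ell^{2k}}\,\delta(v\xi-a)$ is $\sum_{j\ge0}\ell^{-cj}\mathrm c_{\ell^j}(a)\mathbf 1_j$, where $\mathrm c_{\ell^j}(a)$ is Ramanujan's sum. Taking $a=1$ for $\ell\ne q$ and $a=q$ for $\ell=q$ gives
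$$f_\ell^\natural=\mathbf 1_0-\ell^{-c}\mathbf 1_1,\qquad f_q^\natural(v',\xi'')=q^{c+d-1}\big(\mathbf 1_0+(q-1)q^{-c}\mathbf 1_1-q^{1-2c}\mathbf 1_2\big)(v',q\xi'').$$

Because of the averaging, the Mellin transform of $\theta$ is an integral over $(\mathbb A^\times/\mathbb Q^\times)^2$. So replacing $\mathbf 1_0$ by $\mathbf 1_j$ multiplies it by $\ell^{-j(s_1+s_2)}$. For $\Re s_1>d$ and $\Re s_2>e$ we obtain
$$\hat\theta(s_1,s_2):=\iint\theta(z_1,z_2)z_1^{s_1}z_2^{s_2}\,d^\times z_1d^\times z_2=q^{c+d-1+s_2}\,\frac{1+q^{1-c-s_1-s_2}}{\zeta^{(p)}(c+s_1+s_2)}\,\mathcal E(m,\kappa;s_1,s_2).\tag{8}$$
Here $\mathcal E$ is the same transform formed with $\mathbf 1_0$ at every prime $\ell\neq p$. **It is independent of $q$.**

**Continuation of $\mathcal E$.** Since $\kappa$ is good, the terms with $v'=0$ or $\xi''=0$ in the lattice sum defining $\mathcal E$ vanish, and we may include them. The sum is zero unless $z_1,z_2\ll\|m\|^B$. Split each integral at $1$. Where $z_1\le1$, apply Poisson summation in $v'$; where $z_2\le1$, apply it in $\xi''$.

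In each variable the zero frequency gives an exact multiple of $z_1^{-d}$, respectively $z_2^{-e}$. The other frequencies give a factor $O(\|m\|^Bz_i^k)$. Hence $(s_1-d)(s_2-e)\mathcal E$ is holomorphic for $\Re s_1,\Re s_2>-k$. Apply the same argument after integrating by parts twice in $z_2$. This gives
$$\mathcal E\ll\|m\|^B(1+|s_2|)^{-2}\tag{9}$$
in vertical strips, away from the two poles, uniformly in $\kappa$.

**The integral over $A_P$.** Use the coordinates $y_1$ and $\rho_j=y_j/y_{j+1}$, and put $\rho=\prod\rho_j=y_1/y_b$. Then $\prod y_j^{\nu_j}=y_1^\omega\prod\rho_j^{-\omega_j}$. Mellin inversion in $\rho$ gives
$$\int_0^\infty y_1^{\omega+d}(\rho/y_1)^e\,\theta(y_1,\rho/y_1)\,d^\times y_1=\int_{(1)}\hat\theta(d+\omega+s,\,e+s)\,\rho^{-s}\frac{ds}{2\pi i}.$$
Integrate over $\rho_j>t_j(m)$ and insert (8). The result is the exact formula
$$I_P=q^n\sum_\nu\int_{(1)}\big(q^s+q^{-n-\omega-s}\big)\,\Xi_{P,\nu}(s)\,\frac{ds}{2\pi i},$$
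where
$$\Xi_{P,\nu}(s)=\int_{\kappa\text{ good}}\int_{[M]^1}\Psi_{P,\nu}(m,\kappa)\,\frac{\mathcal E(m,\kappa;d+\omega+s,e+s)}{\zeta^{(p)}(k+\omega+2s)}\prod_{j<b}\frac{t_j(m)^{-s-\omega_j}}{s+\omega_j}\,dm\,d\kappa .$$

The function $\Xi_{P,\nu}$ does not depend on $q$. The term $q^{-n-\omega-s}$ contributes $O(1)$ to $I_P$. In the other term, move the contour to $\Re s=\frac14-\frac n2$. This is justified by Lemma 8 and (9), and $\Re(k+\omega+2s)>1$ throughout.

The only possible poles are $s=0$, $s=-\omega$ and $s=-\omega_j$. They are simple by genericity, and each has the form $-\omega_{S,T}$. On $\mathcal D_r^+$ we cross exactly those with $S,T\subset[r]$. The corresponding residues of $\Xi_{P,\nu}$ are holomorphic on the generic part of $\mathcal D_r$. The remaining integral contributes $O(q^{n/2+1/4})$. So $I_P$ has the form required by Proposition 7.

### 5.4. The term $P=G$

We have
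$$I_G=\int_{[G]^1}\Psi_G(g)\int_0^\infty y^\omega\,\Theta(gy)\,d^\times y\,dg .$$
Since $\Psi_G$ decays rapidly, factors $\|g\|^B$ are harmless. By strong approximation we may take $g\in G(\mathbb R)$ with $|\det g|=1$, after replacing $f_p$ by one of its finitely many $K_p$-translates. Note that $\Theta(gy)=0$ unless $y\ll\|g\|^B$. Put
$$\mathfrak v=\frac1{\zeta^{(p)}(k)}\int_{X(\mathbb R)}f_\infty\int_{X(\mathbb Q_p)}f_p,$$
using the measure $\delta(v\xi-1)\,dv\,d\xi$.

**Lemma 9.** *There is a function $\Theta^\flat(g,y)=\mathfrak v+O(\|g\|^By^n)$, independent of $q$ and zero unless $y\ll\|g\|^B$, such that for $y\ge q^{-1/2}$*
$$\Theta(gy)=q^n\Theta^\flat(g,y)+O\big(\|g\|^Bq^ny^{n-1}(qy^2)^{-A_0}\big).$$

*Proof.* Terms with $v\in q\mathbb Z_q^k$ occur only if $q^{1/2}\le qy\ll\|g\|^B$, and are then absorbed by the error. So we may add to $f_q$ the condition that $v$ is primitive. For fixed $v$, Poisson summation on the hyperplane $v\xi=1$ gives
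$$\sum_\xi f((v,\xi)gy)=y^k\sum_{w\in\mathbb Q^k/\mathbb Qv}\hat f(vgy,wgy),\qquad\hat f(v,w)=\int f(v,\xi)\psi(w\xi)\,\delta(v\xi-1)\,d\xi .$$
The local factors have the following properties.

* For $\ell\nmid pq$, $|\hat f_\ell|$ is the indicator that $v$ is primitive and $v\wedge w$ is integral.
* $|\hat f_q|$ is $q^n$ times the indicator that $v$ is primitive and $v\wedge w\equiv0\bmod q$.
* $\hat f_p$ is bounded, and vanishes unless $v$ and $v\wedge w$ are bounded.
* $\hat f_\infty$ is supported on $|v|\asymp1$ and is $O((1+|v\wedge w|)^{-A_0})$.

Consider the terms with $w\notin\mathbb Qv$. Then $\mathfrak b=v\wedge w$ is a nonzero element of $qp^{-B}\bigwedge^2\mathbb Z^k$, and $(\mathfrak b,v)$ determines $w$ modulo $\mathbb Qv$. Given $\mathfrak b$, the vector $v\in p^{-B}\mathbb Z^k$ lies in a fixed plane and has length $\ll\|g\|/y$. So there are $O(\|g\|^By^{-2})$ choices of $v$. These terms total
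$$\ll\|g\|^Bq^ny^{k-2}\sum_{\mathfrak b\ne0}(y^2|\mathfrak b|)^{-A_0},$$
which is within the stated error.

The terms with $w=0$ give $q^n\Theta^\flat$, where $\Theta^\flat=y^k\sum_v\hat f_\infty(vgy,0)\hat f_p(v,0)$ and $v\in\mathbb Z[1/p]^k$ is primitive at all $\ell\ne p$. Remove primitivity by Möbius inversion over integers $a$ prime to $p$. Only $a\ll\|g\|^B/y$ occur. For each such $a$, Poisson summation shows that the multiples of $a$ contribute $a^{-k}\int f_\infty\int f_p+O(\|g\|^By^k)$. Summing over $a$ gives $\Theta^\flat=\mathfrak v+O(\|g\|^By^{k-1})$. ∎

Put
$$\mathcal C(g,\omega)=\frac{\mathfrak v}\omega+\int_0^1(\Theta^\flat-\mathfrak v)y^\omega\,d^\times y+\int_1^\infty\Theta^\flat y^\omega\,d^\times y .$$
This is holomorphic for $\Re\omega>-n$, $\omega\ne0$, and is $O(\|g\|^B)$. By Lemma 9,
$$\int_{q^{-1/2}}^\infty y^\omega\Theta(gy)\,d^\times y=q^n\Big(\mathcal C(g,\omega)-\frac{\mathfrak v\,q^{-\omega/2}}\omega\Big)+O(\|g\|^B|\Delta_r|).\tag{10}$$

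For $y<q^{-1/2}$, substitute $(v,\xi)\mapsto(q\xi^t,q^{-1}v^t)$. This preserves $f_\ell$ for all primes $\ell\ne p$. Also $f_p$ is invariant under the scalar $q\in\mathbb Z_p^\times$. Hence
$$\Theta(gy)=\tilde\Theta\big({}^tg^{-1}(qy)^{-1}\big),$$
where $\tilde\Theta$ is formed with $f_\ell(\xi^t,v^t)$ at $\ell=p,\infty$. It has the same constant $\mathfrak v$. The range $y<q^{-1/2}$ therefore contributes
$$q^{-\omega}\int_{q^{-1/2}}^\infty y^{-\omega}\,\tilde\Theta({}^tg^{-1}y)\,d^\times y.\tag{11}$$

If $r=k$, apply (10) to $\tilde\Theta$ and $-\omega$. Then (11) equals
$$q^n\Big(q^{-\omega}\tilde{\mathcal C}({}^tg^{-1},-\omega)+\frac{\mathfrak v\,q^{-\omega/2}}\omega\Big)+O(\|g\|^B|\Delta_k|),$$
and the two terms involving $q^{-\omega/2}$ cancel.

If $r<k$, then $\Re\omega>n$ on $\mathcal D_r^+$. By Lemma 9, both (11) and the term involving $q^{-\omega/2}$ in (10) are $O(\|g\|^Bq^{n-\Re\omega/2})$, which is admissible.

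Now integrate against $\Psi_G$. Since $0=\omega_{\emptyset,\emptyset}$ and $\omega=\omega_{[k],[k]}$, the term $I_G$ has the required form. Together with (6) and §5.3, this proves Proposition 7. ∎

## 6. Proofs of the theorems

We return to the functions $\Phi,\Phi'$ of §3.

### 6.1. The diagonal coefficient

Take generic $\alpha=\alpha^0+(s,\dots,s)$ and $\beta=\beta^0+(s,\dots,s)$, where $(\alpha^0,\beta^0)$ lies in a small fixed ball of generic points and $s$ is large. Proposition 7 with $r=0$ gives $q^{-n}I(q)\to c_{\emptyset,\emptyset}$. We compute this limit directly.

The functions $|\det|^{-s}\Phi$ and $|\det|^{-s}\Phi'$ satisfy Lemma 4, and their growth exponents do not depend on $s$. By Lemma 5(c), for large $s$ we have $F\ll\min(|\det|,|\det|^{-1})$ on $\mathrm{Mir}(\mathbb A)$. This majorant is integrable on $[H]$.

Represent $h\in[H]$ by an element of $H(\mathbb R)H(\hat{\mathbb Z})$. Then $hu(x)=u(h_qx)h$, and $h_q$ permutes the classes $x$. The function $x\mapsto F(u(x)h)$ on $(\mathbb A/\mathbb Q)^n$ factors through a real torus independent of $q$. The classes $x$ map bijectively onto its $q$-torsion points, which equidistribute. Dominated convergence and Lemma 5(b) give
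$$c_{\emptyset,\emptyset}=\int_{[H]}\int_{(\mathbb A/\mathbb Q)^n}F(u(x)h)\,dx\,dh=\prod_{\ell\le\infty}\int_{N_H\backslash H}W_\ell(h)\overline{W_\ell^*(h)}\,dh .$$
The unfolding is absolutely convergent for large $s$.

The factor at a prime $\ell\ne p$ is (3). The factor at $p$ is a positive constant by Lemma 3. By (W1) and (W3), the factor at $\infty$ is a positive constant times the integral in the definition of $D$. Hence
$$c_{\emptyset,\emptyset}=C_2D(\alpha,\beta),\qquad C_2=C_2(n,\sigma)>0.\tag{12}$$
The generic part of $\mathcal D_0$ is connected, so (12) holds throughout it.

### 6.2. The other coefficients

The functional equation gives
$$\Lambda(\tfrac12+\alpha_i,\pi)\Lambda(\tfrac12+\beta_j,\tilde\pi)=\mathcal N^{-\alpha_i-\beta_j}\Lambda(\tfrac12-\beta_j,\pi)\Lambda(\tfrac12-\alpha_i,\tilde\pi).$$
Therefore
$$\mathcal M(q;\alpha,\beta)=\mathcal N^{-\omega_{S,T}}\,\mathcal M\big(q;(\alpha,\beta)^{S,T}\big).$$
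Take $(\alpha,\beta)\in\mathcal D_k$ such that both arguments are generic. Expand both sides by Propositions 6 and 7, and divide by $q^n$. We obtain a finite relation $\sum_j\gamma_jq^{\lambda_j}=O(q^{-1/4})$ along the primes, with distinct $\lambda_j$ satisfying $|\lambda_j|<\frac18$.

All the $\gamma_j$ in such a relation vanish. To see this, choose real numbers $x_i$ for which the square matrix $(e^{\lambda_jx_i})$ is invertible. By the prime number theorem there are primes $q_i\sim qe^{x_i}$. Applying the relation at the $q_i$ and inverting gives $\gamma_jq^{\lambda_j}=O(q^{-1/4})$, so $\gamma_j=0$.

Comparing the coefficients of $q^{-\omega_{S,T}}$ and using (12), we find
$$c_{S,T}(\alpha,\beta)=C_2\,\mathcal N_\sigma^{-\omega_{S,T}}D\big((\alpha,\beta)^{S,T}\big).$$
For $S,T\subset[r]$ this extends by analytic continuation to the generic part of $\mathcal D_r$. Put $C=C_2/C_1$. We have proved, locally uniformly on the generic part of $\mathcal D_r^+$, that
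$$\mathcal M(q;\alpha,\beta)=Cq^n\sum_{S,T\subset[r]}\mathcal N^{-\omega_{S,T}}D\big((\alpha,\beta)^{S,T}\big)+O(|\Delta_r|).\tag{13}$$

### 6.3. Proof of Theorem 1

Fix $\tau>k$ and consider the point
$$\alpha=\beta=(\underbrace{0,\dots,0}_r,\tau,\dots,\tau).\tag{14}$$
Only finitely many excluded hyperplanes meet a small neighbourhood of it. Choose a small polydisc centred at (14), with radii decreasing so fast that its distinguished boundary avoids them. Then (13) holds uniformly on that boundary.

By Cauchy's formula and the last assertion of Proposition 6, $\mathcal M$ converges absolutely and is holomorphic in the polydisc. The function $D$ is symmetric in $\alpha$ and in $\beta$, and
$$D^*=D\prod_{i,j\le r}(\alpha_i+\beta_j)$$
is holomorphic near (14). By the standard residue calculation [CFKRS, §§2.5, 2.7], the sum in (13) is then holomorphic there too. Its value at (14) is a polynomial in $\log\mathcal N$ of degree at most $r^2$, in which $(\log\mathcal N)^{r^2}$ has coefficient $g_r$ times the value of $D^*$.

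Apply the maximum principle to the error in (13) divided by $\Delta_r$. This shows that (13) holds uniformly in the polydisc. The case $r=k$ is Theorem 1. ∎

### 6.4. Proof of Theorem 2

Let $\mathcal U$ be the set of $\mu\in\mathbb C^n/S_n$ with $-\bar\mu=\mu$ and all $|\Re\mu_j|\le\vartheta$. By (W5) it contains every $\mu_\pi$. The function
$$\mathcal G(\mu)=\prod_j|\Gamma_{\mathbb R}(\tfrac12+\mu_j)|^{2r}\,|\Gamma_{\mathbb R}(\tfrac12+\tau+\mu_j)|^{2(k-r)}$$
is positive and continuous on $\mathcal U$. For $0\le r\le k$, with $g_0=1$, formula (13) at the point (14) gives
$$\frac1{q^n(\log q)^{r^2}}\int_{\mathcal F(q)}(V\mathcal G)(\mu_\pi)\,|L(\tfrac12,\pi)|^{2r}|L(\tfrac12+\tau,\pi)|^{2(k-r)}\,d\pi\ \longrightarrow\ Cg_r\,a_r(\tau)\int V\mathcal G\,d_{\rm pl}\mu,\tag{15}$$
where
$$a_r(\tau)=\Big(1-\frac1p\Big)^{r^2}\,\frac{\zeta^{(p)}(1+\tau)^{2r(k-r)}\,\zeta^{(p)}(1+2\tau)^{(k-r)^2}}{\zeta^{(p)}(k+2(k-r)\tau)} .$$

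Both sides of (15) are integrals of $V$ against positive measures on $\mathcal U$. The case $V=1$ shows that their masses are bounded. The Fourier–Laplace transforms of symmetric functions in $C_c^\infty(\mathbb R^n)$ form a subalgebra of $C_0(\mathcal U)$. It separates points, has no common zero, and is closed under complex conjugation. By the Stone–Weierstrass theorem, the measures converge vaguely. So (15) also holds with $V\mathcal G$ replaced by $\mathbf 1[\Im\mu\in\Omega]$, whose discontinuities form a null set for the limit measure.

Finally, $L(\frac12+\tau,\pi)=1+O_n(2^{-\tau})$ uniformly in $\pi$, and $a_r(\tau)\to a_r$ as $\tau\to\infty$, with $a_0=1$. By positivity we may let $q\to\infty$ and then $\tau\to\infty$. This gives
$$\int_{\mathcal F(q,\Omega)}|L(\tfrac12,\pi)|^{2r}\,d\pi\sim C\,a_rg_r\,q^n(\log q)^{r^2}\int_{i\Omega}d_{\rm pl}\mu\qquad(0\le r\le n+1),$$
which proves Theorem 2. ∎

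## References

[A] J. Arthur, *A trace formula for reductive groups I*, Duke Math. J. 45 (1978).

[BZ] I. Bernstein, A. Zelevinsky, *Representations of the group GL(n,F) where F is a non-archimedean local field*, Russian Math. Surveys 31 (1976); *Induced representations of reductive p-adic groups I*, Ann. Sci. ÉNS 10 (1977).

[Bl] V. Blomer, *Period integrals and Rankin–Selberg L-functions on GL(n)*, GAFA 22 (2012).

[BBM] V. Blomer, J. Buttcane, P. Maga, *Applications of the Kuznetsov formula on GL(3) II: the level aspect*, Math. Ann. 369 (2017).

[BH] V. Blomer, G. Harcos, *A hybrid asymptotic formula for the second moment of Rankin–Selberg L-functions*, arXiv:1011.1961.

[Č] M. Čech, *Moments of real Dirichlet L-functions and multiple Dirichlet series*, arXiv:2402.07473.

[CL] V. Chandee, X. Li, *The sixth moment of automorphic L-functions*, arXiv:1708.08406.

[CLMR1] V. Chandee, X. Li, K. Matomäki, M. Radziwiłł, *The sixth moment of Dirichlet L-functions at the central point*, preprint (2024).

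[CLMR2] V. Chandee, X. Li, K. Matomäki, M. Radziwiłł, *The eighth moment of Dirichlet L-functions II*, Duke Math. J. 173 (2024).

[Co] J. Cogdell, *Lectures on L-functions, converse theorems, and functoriality for GL(n)*, Fields Inst. Monogr. 20 (2004).

[CFKRS] J. B. Conrey, D. Farmer, J. Keating, M. Rubinstein, N. Snaith, *Integral moments of L-functions*, Proc. London Math. Soc. 91 (2005).

[CIS] J. B. Conrey, H. Iwaniec, K. Soundararajan, *The sixth power moment of Dirichlet L-functions*, GAFA 22 (2012).

[DGG] A. Diaconu, P. Garrett, D. Goldfeld, *Moments for L-functions for GL(r)×GL(r−1)*, in Contributions in Analytic and Algebraic Number Theory, Springer (2012).

[DJN] J. Dobrowolski, S. Jana, R. Nunes, *Regularized spectral expansion of a Rankin–Selberg period and moments*, arXiv:2609.01358.

[GK] D. Goldfeld, A. Kontorovich, *On the determination of the Plancherel measure for Lebedev–Whittaker transforms on GL(n)*, Acta Arith. 155 (2012).

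[Gr] D. Grayson, *Reduction theory using semistability*, Comment. Math. Helv. 59 (1984).

[IY] A. Ichino, S. Yamana, *Periods of automorphic forms: the case of GL(n+1)×GL(n)*, Compos. Math. 151 (2015).

[JPSS] H. Jacquet, I. Piatetski-Shapiro, J. Shalika, *Conducteur des représentations du groupe linéaire*, Math. Ann. 256 (1981).

[JS1] H. Jacquet, J. Shalika, *On Euler products and the classification of automorphic representations I*, Amer. J. Math. 103 (1981).

[JS2] H. Jacquet, J. Shalika, *The Whittaker models of induced representations*, Pacific J. Math. 109 (1983).

[J] S. Jana, *The second moment of GL(n)×GL(n) Rankin–Selberg L-functions*, arXiv:2012.07817.

[KS] J. Keating, N. Snaith, *Random matrix theory and ζ(1/2+it)* and *Random matrix theory and L-functions at s=1/2*, Comm. Math. Phys. 214 (2000).

[LRS] W. Luo, Z. Rudnick, P. Sarnak, *On the generalized Ramanujan conjecture for GL(n)*, Proc. Sympos. Pure Math. 66, Part 2 (1999).

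[Ma] N. Matringe, *Essential Whittaker functions for GL(n)*, Doc. Math. 18 (2013).

[MW] C. Mœglin, J.-L. Waldspurger, *Spectral Decomposition and Eisenstein Series*, Cambridge University Press (1995).

[Re] M. Reeder, *Old forms on GL(n)*, Amer. J. Math. 113 (1991).

[St] E. Stade, *Mellin transforms of GL(n,ℝ) Whittaker functions*, Amer. J. Math. 123 (2001); *Archimedean L-factors on GL(n)×GL(n) and generalized Barnes integrals*, Israel J. Math. 127 (2002).

[Wa] N. Wallach, *Real Reductive Groups II*, Academic Press (1992).
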